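\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Hy{\mathbb{H}}
\def\G{\Gamma}
\def\W{\mathcal{W}}
\def\N{\mathcal{N}}

\title{Subgroups of direct products of 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
If a finitely presented subdirect product of two finite-volume hyperbolic
3-manifold groups meets both factors, then it is virtually the kernel of a map
to $\Z^k$ with $k\le2$. We determine which kernels occur, and prove a structure
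theorem for any number of arbitrary 3-manifold factors. It follows that the
membership problem is solvable for every finitely presented subgroup of a
direct product of 3-manifold groups.
\end{abstract}

\section{Introduction}

A direct product of two free groups has finitely generated subgroups with
unsolvable membership problem \cite{Mih}. Baumslag and Roseblade \cite{BR}
showed that its finitely presented subgroups, by contrast, are virtually
products of free groups. Bridson and Howie \cite{BH} carried this theorem over
to limit groups, and a structure theory for any number of factors followed,
with solutions to the membership and conjugacy problems
\cite{BM,BHMS1,BHMS2,BW}. There can be no such theory for products of hyperbolic
groups \cite{BBMS} or for right-angled Artin groups \cite{Br}. This leaves the
problem of deciding which classes of groups behave as free groups do
(cf.~\cite{Ku,CL1}).

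For 3-manifold groups only special cases have been understood. Products of
Seifert groups can be studied through their Fuchsian quotients, as in
\cite{BRS}. Casals-Ruiz and Lopez de Gamiz Zearra \cite{CL1,CL2} treat certain
graphs of free abelian groups with cyclic edge groups, among them the
graph-manifold groups that are right-angled Artin groups. All of this work
relies on splittings over small subgroups, and a closed hyperbolic 3-manifold
group has none. Its $\ell^2$-Betti numbers vanish too, so criteria such as
those of \cite{PT,SP} give no information. As far as we know, it was open whether
a product of two such groups can have a finitely presented subgroup with
unsolvable membership problem. Here we settle the question for all 3-manifold
groups.

Call a group {\em reduced} if it is the fundamental group of a compact
orientable 3-manifold, is non-trivial and torsion-free, and has no non-trivial
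abelian normal subgroup. Up to finite index, this excludes only the polycyclic
and Seifert groups.

\begin{theorem}\label{two}
Let $S\subset\G_1\times\G_2$ be a subdirect product of reduced groups with
$L_i=S\cap\G_i$ non-trivial for $i=1,2$, and let $Q=\G_1/L_1=\G_2/L_2$.
Then $S$ is finitely presented if and only if $Q$ has a subgroup of finite
index $Q_0\cong\Z^k$, with $k\le2$, such that for every epimorphism
$\phi:Q_0\to\Z$ the preimage of $\ker\phi$ is finitely generated in at least
one of $\G_1,\G_2$.
\end{theorem}

The last condition says that $\phi$ comes from a fibration of a finite cover
of one of the two manifolds. With more factors we have:

\begin{theorem}\label{many}
Let $S\subset\G_1\times\dots\times\G_n$ be a finitely presented subdirect
product of 3-manifold groups, and let $L_i=S\cap\G_i$. Suppose that for each
$i$, either $\G_i$ is virtually polycyclic or $L_i$ is not. Then every
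$\G_i/L_i$ is virtually polycyclic.
\end{theorem}

Examples \ref{ex1} and \ref{ex2} show that $k=2$ occurs in the first theorem
and that ``polycyclic'' cannot be replaced by ``nilpotent'' in the second.

\begin{corollary}\label{decide}
Let $S$ be any finitely presented subgroup of a direct product $D$ of finitely
many 3-manifold groups.
\begin{enumerate}
\item The membership problem for $S$ in $D$ is solvable.
\item If the factors are torsion-free Kleinian groups, then $S$ is closed in
the profinite topology of $D$ and is conjugacy separable. In particular its
conjugacy problem is solvable.
\end{enumerate}
\end{corollary}

The starting point is the mechanism of \cite{BH}, which goes back in part to
Miller \cite{Mil}. A stable letter lying in $L_1$ commutes with everything that
comes from the other factor, so Fox calculus makes it into a 1-cycle. Stable
letters in both factors give one independent 2-cycle for each double coset of
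the edge groups, and finite presentability bounds their number. For Kleinian
groups we replace the stable letter by a square-summable cycle in $L_i$, and
the edge group by a cocycle that comes from a function on the sphere at
infinity. The size of this cocycle is governed by a Green's function on $Q$.
If $Q$ is not virtually nilpotent then the Green's function is square-summable,
and we obtain infinitely many almost orthogonal 2-cycles.

We use the following notation throughout. For a subdirect product
$S\subset\G_1\times\dots\times\G_n$, the projections are $p_i:S\to\G_i$. The
group $L_i=S\cap\G_i$ is normal in $\G_i$ and centralises $\ker p_i$. We put
$$Q_{ij}=S/(\ker p_i)(\ker p_j).$$
This is a quotient of $\G_i/L_i$ and of $\G_j/L_j$, and the image of $S$ in
$\G_i\times\G_j$ is the fibre product over it. We write $Q$ for $Q_{12}$, a bar
for images in $Q$, and $h$ for Hirsch length.

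The paper ends with a conjecture about three or more factors.

\section{Splittings and normal subgroups of 3-manifold groups}

Standard facts about 3-manifolds that are quoted without a reference can be
found in \cite{AFW}.

\subsection{Reduced groups}\label{reduced}

Our 3-manifold groups are finitely generated. By Scott's core theorem, their
finitely generated subgroups are fundamental groups of compact 3-manifolds. A
{\em Kleinian group} is a finitely generated, torsion-free, discrete subgroup of
${\rm PSL}_2(\C)$. A {\em surface group} is the fundamental group of a compact
orientable surface. Non-abelian Kleinian groups and surface groups are reduced,
and so are subgroups of finite index in reduced groups.

Every 3-manifold group has a subgroup of finite index $\G$ such that
\begin{equation}\label{rad}
\G/R \text{ is trivial or reduced, for some polycyclic normal } R\subset\G .
\end{equation}
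(For a circle bundle over a hyperbolic surface, $R$ is the fibre subgroup.)
Property (\ref{rad}) passes to subgroups of finite index.

By geometrisation, a reduced group is a non-trivial free product, or is
Kleinian, or is {\em toroidal}. The last term means that it is the group of an
irreducible manifold with incompressible boundary and non-trivial JSJ torus
decomposition. A toroidal group acts minimally on its JSJ tree with edge groups
$\Z^2$. Each vertex group is non-abelian Kleinian, or Seifert with hyperbolic
base, or contains the adjacent edge group with index two. Not all are of the
third kind.

A {\em standard tree} for a reduced group is its JSJ tree or the Bass--Serre
tree of a non-trivial free product decomposition. Thus a reduced group that is
not Kleinian has a standard tree.

\begin{lemma}\label{tree}
Let $T$ be a standard tree for a reduced group $\G$. Every non-trivial normal
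subgroup $L\subset\G$ contains a hyperbolic element and acts minimally on $T$.
\end{lemma}

\begin{proof}
If all elements of $L$ are elliptic, then $L$ fixes a vertex, and hence all of
$T$, or else it fixes an end. Either way each finite subset of $L$ fixes an
edge, so $L$ is abelian, which is excluded. The minimal subtree of $L$ is
$\G$-invariant, so it is $T$.
\end{proof}

\subsection{Subgroups that contain a normal subgroup}

A subgroup of a group $V$ is a {\em virtual fibre} if it is commensurable with
a finitely generated kernel of an epimorphism $V'\to\Z$, where $V'$ has finite
index in $V$. By the tameness and covering theorems \cite{Ag1,CG,Ca}, a finitely
generated subgroup of a torsion-free lattice in ${\rm PSL}_2(\C)$ whose limit
set is the whole sphere has finite index or is a virtual fibre.

We also need a theorem of Peterson and Thom \cite[\S5]{PT}: if
$b_1^{(2)}(G)>0$, then every finitely generated subgroup of $G$ that contains an
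infinite normal subgroup of $G$ has finite index. It applies to a free product
of two infinite groups, and to a group with a finite 2-dimensional classifying
space of negative Euler characteristic.

\begin{lemma}\label{fg}
Let $\G$ be reduced. Let $U\subset\G$ be a finitely generated subgroup of
infinite index that contains a non-trivial normal subgroup of $\G$. Then either
$\G$ is Kleinian and $U$ is a virtual fibre, or $\G$ is toroidal and $U$ meets
each vertex group $V$ in a virtual fibre of $V$. Moreover:
\begin{enumerate}
\item[(a)] some cyclic subgroup of $\G$ has finitely many orbits on $\G/U$;
\item[(b)] the indices $[U':U]$ are finite and bounded, as $U'$ runs over the
finitely generated subgroups of infinite index in $\G$ that contain $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Peterson--Thom theorem, $\G$ is the group of an irreducible manifold with
empty or toral boundary. If $\G$ is Kleinian then it is a lattice. The limit set
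of $U$ is the whole sphere, so $U$ is a virtual fibre and (a) follows.

Let $\G$ be toroidal, with JSJ tree $T$. By Lemma \ref{tree}, $U$ acts minimally
on $T$. Hence $U\backslash T$ is finite and, the edge groups being finitely
generated, so are the vertex stabilisers in $U$. Let $V=\G_v$ be a vertex group
that is not virtually abelian. It acts as a lattice on $\Hy^3$ or, modulo the
fibre subgroup, on $\Hy^2$. The edges at $v$ correspond to a dense set of
parabolic points, on which $U\cap V$ has finitely many orbits. So the domain of
discontinuity of $U\cap V$ is empty. It follows that $U\cap V$ has finite index
in $V$ or is a virtual fibre. (In the Seifert case it has finite index modulo
the fibre subgroup, and the alternative depends on whether it meets that
subgroup.)

In the first case $U$ meets every edge group at $v$ in a subgroup of rank 2, and
in the second case in a subgroup of rank 1. At the remaining vertices the
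adjacent edge groups coincide. So this rank is the same for all edges of $T$. If
it were 2, then $U$ would have finite index in $\G$, because $U\backslash T$ is
finite. Thus it is 1, and $U$ meets every vertex group in a virtual fibre. An
edge group $C$ has finitely many orbits on $\G/U$, each with an infinite cyclic
stabiliser. An element of $C$ that has no non-trivial power in any of these
stabilisers gives (a).

In the Kleinian case $U$ is the group of a hyperbolic 2-manifold. In the
toroidal case it is a finite graph of finitely generated free groups, not all
cyclic, with infinite cyclic edge groups. So $U$ has a finite 2-dimensional
classifying space and $\chi(U)<0$. The same is true of any $U'$ as in (b). The
Peterson--Thom theorem gives $[U':U]<\infty$, and then
$[U':U]=\chi(U)/\chi(U')\le|\chi(U)|$.
\end{proof}

\subsection{Fibred classes}\label{fibred}

Let $\G$ be reduced and let $\Sigma(\G)\subset H^1(\G,\R)\smallsetminus\{0\}$ be
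its Bieri--Neumann--Strebel invariant. By \cite{BNS,Th}, it is the union of the
cones on the open fibred faces of the Thurston norm ball. So
$\Sigma(\G)=-\Sigma(\G)$, and $\Sigma(\G)$ is a finite disjoint union of open,
convex, rational polyhedral cones. In particular it does not contain all the
non-zero vectors of a plane.

An epimorphism $\G\to\Z$ lies in $\Sigma(\G)$ if and only if its kernel is
finitely generated. The kernel is then a non-abelian surface group, by
Stallings' fibration theorem. Since $\Sigma(\G)$ is symmetric, the kernel is
finitely generated whenever it is the ascending union of the conjugates of a
finitely generated subgroup under the powers of one element.

\section{Homological algebra with square-summable coefficients}

\subsection{A substitute for the stable letter}

Let $\G\to Q$ be an epimorphism of countable groups, and identify each $q\in Q$
with its fibre in $\G$. For a function $w:\G\to\C$ put
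$$[w](q)=\sum_{g\in q}|w(g)|^2 .$$
Let $\W$ be the vector space of those $w$ for which $[w]\in\ell^2(Q)$. It is
invariant under left and right translations. Groups will always act on
functions by right translation, $(gw)(x)=w(xg)$.

Let $L$ be a subgroup of the kernel of $\G\to Q$. A {\em witness for $L$} is a
function $f:\G\to\C$ together with a free subgroup $E=\<a_1,a_2\>\subset L$ of
rank two, such that
\begin{itemize}
\item $c(g):=gf-f$ lies in $\W$ for all $g\in\G$, and
\item $f|_E$ is not the sum of a constant and an element of $\ell^2(E)$.
\end{itemize}

Write $\N(E)$ for the algebra of bounded operators on $\ell^2(E)$ that commute
with left translations. It is the von Neumann algebra generated by the right
translations. If $E$ is a subgroup of a group $G$, then $\N(E)$ acts, one coset
at a time, on the functions on $G$ that are square-summable on each coset $gE$.
This action commutes with left translations of $G$. In particular $\N(E)$ acts
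on $\ell^2(G)$ by bounded operators, and it acts on $\W$.

\begin{lemma}\label{fox}
Given a witness, there are $\alpha_1,\alpha_2\in\N(E)$ such that
$$\sum_j\alpha_j(a_j-1)=0\qquad\text{and}\qquad
w:=\sum_j\alpha_j\,c(a_j)\ne0 .$$
\end{lemma}

\begin{proof}
Define $\partial:\ell^2(E)\to\ell^2(E)^2$ by
$\partial u=((a_1-1)u,(a_2-1)u)$. Its image is closed, because $E$ is not
amenable. The restriction of $(c(a_1),c(a_2))$ to $E$ is not of the form
$\partial u$, since $f-u$ would then be constant on $E$. The orthogonal
projection onto $({\rm im}\,\partial)^\perp$ is a $2\times2$ matrix over
$\N(E)$, and one of its rows is the required pair.
\end{proof}

The first equation takes over the role that the identity $(t-1)M=0$ plays in
\cite[Lemma 3.1]{BH}.

\subsection{Almost orthogonal cycles}

The next result replaces the Double Coset Lemma \cite[Theorem 2.5]{BH}. We use
only the basic properties of von Neumann dimension \cite[Chapter 1]{Lu}.

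\begin{theorem}\label{cosets}
Let $S\subset\G_1\times\dots\times\G_n$ be a finitely presented subdirect
product of arbitrary groups. If $L_i$ has a witness with respect to $\G_i\to Q$
for $i=1,2$, then $Q$ is finite.
\end{theorem}

\begin{proof}
Let the witnesses be $f_1$, $E_1=\<a_1,a_2\>$ and $f_2$, $E_2=\<b_1,b_2\>$, with
cocycles $c_i:\G_i\to\W_i$. Lemma \ref{fox} provides $\alpha_j,w_1$ and
$\beta_l,w_2$. Replacing $f_i$ by a multiple of a left translate, we may assume
that $w_1(1)=w_2(1)=1$. Let $G\subset\G_1\times\G_2$ be the image of $S$. We
compute in the bar complex of $S$ with coefficients in $\ell^2(G)$.

\smallskip\noindent{\em Cocycles.}
For $x\in\G_1$ and $u_i\in\W_i$, define a function on $G$ by
$$\rho_x(u_1\otimes u_2)(g_1,g_2)=u_1(x^{-1}g_1)\,u_2(g_2).$$
Since $G$ is the fibre product over $Q$,
\begin{equation}\label{norm}
\|\rho_x(u_1\otimes u_2)\|^2=\sum_{q\in Q}[u_1](\bar x^{-1}q)\,[u_2](q)
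\le\|[u_1]\|_2\,\|[u_2]\|_2 .
\end{equation}
So $\rho_x:\W_1\otimes\W_2\to\ell^2(G)$ is a map of $S$-modules. Writing $s_i$
for $p_i(s)$, the cup product
$$\Omega(s,s')=c_1(s_1)\otimes s_2\,c_2(s_2')$$
is a 2-cocycle of $S$. Hence $\rho_x\Omega$ is a 2-cocycle with values in
$\ell^2(G)$.

\smallskip\noindent{\em Cycles.}
For $y\in\G_1$ put $a_j^y=ya_jy^{-1}$. This lies in $L_1$, and therefore in $S$.
Let $\alpha_j^y=y\alpha_jy^{-1}\in\N(yE_1y^{-1})$. As $yE_1y^{-1}$ and $E_2$ are
commuting subgroups of $G$, the algebras $\N(yE_1y^{-1})$ and $\N(E_2)$ act on
$\ell^2(G)$ and commute with each other. For a 2-cochain $\Theta$ define
$$\tau_y(\Theta)=\sum_{j,l}\alpha_j^y\beta_l
\bigl(\Theta(a_j^y,b_l)-\Theta(b_l,a_j^y)\bigr)\ \in\ \ell^2(G).$$
If $a$ and $b$ commute, then
$$\delta\psi(a,b)-\delta\psi(b,a)=(a-1)\psi(b)-(b-1)\psi(a).$$
So $\tau_y$ vanishes on coboundaries, by Lemma \ref{fox}.

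We have $\Omega(a_j^y,b_l)=c_1(a_j^y)\otimes c_2(b_l)$ and
$\Omega(b_l,a_j^y)=0$. The cocycle identity gives
$c_1(a_j^y)=yc_1(a_j)+y(a_j-1)c_1(y^{-1})$, whence
$\sum_j\alpha_j^yc_1(a_j^y)=yw_1$. Therefore
$$t_{x,y}:=\tau_y(\rho_x\Omega)=\rho_x(yw_1\otimes w_2).$$
In particular $t_{x,x}(1)=1$. By (\ref{norm}),
$$\|t_{x,y}\|^2=\sum_{q\in Q}[w_1](\bar x^{-1}q\bar y)\,[w_2](q)\ \le\
C:=\|[w_1]\|_2\,\|[w_2]\|_2 .$$
If one of $\bar x,\bar y$ is fixed, then the sum is a matrix coefficient of a
regular representation of $Q$. So it tends to $0$ as the other leaves every
finite set.

\smallskip\noindent{\em Counting.}
Suppose that $Q$ is infinite, and fix $k\ge1$. We can choose $x_1,\dots,x_k$ in
turn so that $\|t_{x_\mu,x_\nu}\|^2\le1/k$ for all $\mu\ne\nu$. Then the vector
$$v_\mu=(t_{x_\mu,x_1},\dots,t_{x_\mu,x_k})\in\ell^2(G)^k$$
satisfies $\|v_\mu\|^2\le C+1$ and $\<v_\mu,e_\mu\>=1$. Here $e_\mu$ is the unit
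vector at the identity in the $\mu$-th summand.

If $S$ has a presentation with $m$ relators, then $\Z$ has a free resolution $F$
with $F_2=(\Z S)^m$. Fix a chain equivalence $\kappa$ from the bar resolution to
$F$. Every 2-cocycle is cohomologous to $\xi\circ\kappa$ for some
$\xi\in{\rm Hom}_S(F_2,\ell^2(G))=\ell^2(G)^m$. Each value of $\xi\circ\kappa$ is
a fixed $\Z S$-linear combination of the coordinates of $\xi$. Hence
$$\xi\mapsto\bigl(\tau_{x_1}(\xi\circ\kappa),\dots,
\tau_{x_k}(\xi\circ\kappa)\bigr)$$
is a bounded operator $\ell^2(G)^m\to\ell^2(G)^k$ that commutes with left
translations, and its image contains every $v_\mu$.

Let $\Pi$ be the orthogonal projection onto the closure of this image. The
closure has von Neumann dimension at most $m$; that is,
$\sum_\mu\|\Pi e_\mu\|^2\le m$. On the other hand
$$1=\<v_\mu,\Pi e_\mu\>\le(C+1)^{1/2}\,\|\Pi e_\mu\| .$$
Thus $k\le m(C+1)$ for every $k$, which is absurd.
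\end{proof}

\subsection{A Green's function estimate}

We build witnesses from functions on the sphere at infinity, as is usual in
$\ell^p$-cohomology \cite{BP}. The estimate that makes this work is a standard
truncation argument in potential theory. It is a form of the fact that two
random walks in dimension at least five meet only finitely often.

\begin{prop}\label{green}
Let $\G$ be a non-abelian Kleinian group and let $\G\to Q$ be an epimorphism
with kernel $N$. If $Q$ is not virtually nilpotent, then every non-trivial
$L\subset N$ that is normal in $\G$ has a witness.
\end{prop}

\begin{proof}
Use the ball model of $\Hy^3$, with centre $o$, and put
$$P(q)=\sum_{g\in q}e^{-2d(o,go)} .$$
We first show that $P\in\ell^2(Q)$.

By Gromov's theorem, in the form given in \cite{DW}, balls of radius $r$ in $Q$
have at least ${\rm const}\cdot r^5$ elements. Hence \cite{CS} every finitely
supported function $v$ on $Q$ satisfies the Sobolev inequality
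\begin{equation}\label{sob}
\|v\|_{10/3}^2\le C_1\sum_{q,s}|v(q)-v(q\bar s)|^2,
\end{equation}
where $s$ runs over a fixed finite generating set of $\G$.

For $R>1$ define
$$\varphi_R(x)=\int_{\max(1,d(o,x))}^R\frac{dr}{4\pi\sinh^2r}$$
if $d(o,x)\le R$, and $\varphi_R(x)=0$ otherwise. The function
$u_R(x)=\sum_{\gamma\in N}\varphi_R(\gamma x)$ descends to a compactly supported
Lipschitz function on $X=N\backslash\Hy^3$. Fix $t>0$ and let $z=\min(u_R,t)$.
Unfolding the sum and integrating in polar coordinates, we find that
$$\int_X|\nabla z|^2=\int_X\nabla u_R\cdot\nabla z
=\int_{\Hy^3}\nabla\varphi_R\cdot\nabla z=z_1-z_R\le t,$$
where $z_r$ is the mean of $z$ on the sphere of radius $r$ about $o$.

Let $B$ be the unit ball about $o$, and let $v(q)$ be the mean of $z$ on $gB$,
for any $g\in q$. Then $v$ has finite support. Choose a ball $B'$ that contains
$B$ and each $sB$. By the Poincar\'e inequality,
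$$|v(q)-v(q\bar s)|^2\le C_2\int_{gB'}|\nabla z|^2 .$$
Each point of $\Hy^3$ lies in boundedly many $\G$-translates of $B'$. So summing
over $q$ and using (\ref{sob}) gives $\|v\|_{10/3}^2\le C_3t$, with $C_3$
independent of $R$ and $t$.

As $R\to\infty$, the functions $\varphi_R(x)$ increase to a limit that is at
least a positive constant times $e^{-2d(o,x)}$. So there is $\epsilon>0$ such
that $\lim u_R\ge\epsilon P(q)$ on $gB$ whenever $g\in q$. By monotone
convergence, $\|\min(\epsilon P,t)\|_{10/3}^2\le C_3t$. Therefore
$$\#\{q:\epsilon P(q)\ge t\}\le(C_3/t)^{5/3}\qquad\text{for all }t>0.$$
It follows that $P$ is bounded and, as $5/3<2$, that $P\in\ell^2(Q)$.

The group $L$ is non-elementary, so it contains a free group $E$ of rank two.
Let $\lambda$ be a linear function on $\R^3$ that is not constant on the limit
set of $E$, and put $f(g)=\lambda(go)$. Then $f|_E$ has no limit at infinity, so
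it is not a constant plus an $\ell^2$ function. A hyperbolic ball of fixed radius
about $xo$ has Euclidean diameter $O(e^{-d(o,xo)})$. So for each $g\in\G$ there
is a constant $C_g$ with $|f(xg)-f(x)|\le C_ge^{-d(o,xo)}$ for all $x\in\G$. Thus
$[gf-f]\le C_g^2P$, and $gf-f\in\W$.
\end{proof}

\section{The common quotient of two factors}\label{pairs}

In this section $S\subset\G_1\times\dots\times\G_n$ is a finitely presented
subdirect product of reduced groups, and every $L_i$ is non-trivial. These
hypotheses survive if we replace $S$ by a subgroup of finite index and each
$\G_i$ by the projection of that subgroup. We allow $n>2$ until subsection
\ref{finish}, because the image of $S$ in $\G_1\times\G_2$ is not yet known to be
finitely presented.

\subsection{The quotient is virtually polycyclic}

Theorem \ref{cosets} and Proposition \ref{green} together give:

\begin{prop}\label{klein}
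If $\G_1$ and $\G_2$ are Kleinian, then $Q$ is virtually nilpotent.
\end{prop}

For the other reduced groups we use a geometric form of the stable letter
argument (cf.~\cite{Mil}, \cite{BH}, \cite{CL1}).

\begin{lemma}\label{edge}
If $C$ is an edge group of a standard tree $T$ for $\G_1$, then the preimage of
$\bar C$ in $\G_2$ is finitely generated.
\end{lemma}

\begin{proof}
Let $S$ act on $T$ through $p_1$. Since $S$ is finitely presented, there is a
minimal $S$-tree $T'$ with finitely generated edge stabilisers and an
equivariant map $T'\to T$ that sends edges onto edges \cite[\S2]{GL}. By Lemma
\ref{tree}, some $t\in L_1$ is hyperbolic on $T$, and hence on $T'$.

Each $s\in\ker p_1$ commutes with $t$, so it acts on the axis of $t$ in $T'$ as a
translation. If this translation were non-trivial, some $s^at^b$ with $b\ne0$
would be elliptic on $T'$. It would then be elliptic on $T$, where it acts as
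$t^b$. So $\ker p_1$ fixes the axis pointwise. Being normal, it fixes all of
$T'$.

The stabiliser $A$ of a suitable edge of $T'$ therefore satisfies
$\ker p_1\subset A\subset p_1^{-1}(C)$. As $A$ and $C$ are finitely generated, so
is $p_1^{-1}(C)$. Its image under $p_2$ is the preimage of $\bar C$.
\end{proof}

\begin{prop}\label{poly}
The group $Q$ is virtually nilpotent, or else virtually polycyclic with
$h(Q)=3$.
\end{prop}

\begin{proof}
Polycyclic groups of Hirsch length at most 2 are virtually abelian. So by
Proposition \ref{klein} it is enough to assume that $\G_1$ has a standard tree
and show that $Q$ is virtually polycyclic with $h(Q)\le3$.

Let $C$ be an edge group. The preimage of $\bar C$ in $\G_2$ is finitely
generated and contains $L_2$. If it has finite index or is a virtual fibre, we
are done, as $\bar C$ is abelian of rank at most 2. So by Lemma \ref{fg} we may
assume that $\G_2$ is toroidal.

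Now exchange the roles of the factors. We are done unless $\G_1$ is also
toroidal and each of its vertex groups $V$ has a virtual fibre whose image in $Q$
is abelian of rank at most 2. In that case each $\bar V$ is virtually polycyclic
with $h(\bar V)\le3$, and we may assume that it has infinite index in $Q$.

Let $C\subset V$ be an adjacent edge group. The preimages of $\bar C$ and
$\bar V$ in $\G_2$ are finitely generated and of infinite index. So
$[\bar V:\bar C]<\infty$, by Lemma \ref{fg}(b). This holds for every incident
pair in the tree, so all conjugates of $\bar C$ in $Q$ are commensurable. Hence
$Q$ acts transitively on a connected, locally finite graph with vertex set
$Q/\bar C$.

By Lemma \ref{fg}(a), a cyclic subgroup has finitely many orbits on this graph,
which therefore has linear growth. By Trofimov's theorem on transitive graphs of
polynomial growth \cite{Tr}, $Q$ has a normal subgroup $K$ with finite orbits on
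the graph such that $Q/K$ is virtually cyclic. Then $K\cap\bar C$ has finite
index in $K$, and the result follows.
\end{proof}

\subsection{Fibrations}

We say that $\G_i$ {\em fibres along} an epimorphism $\phi:Q\to\Z$ if the
preimage of $\ker\phi$ in $\G_i$ is finitely generated.

\begin{lemma}\label{one}
For every epimorphism $\phi:Q\to\Z$, at least one of $\G_1,\G_2$ fibres along
$\phi$.
\end{lemma}

\begin{proof}
By \cite{BS}, the map $S\to Q\to\Z$ is dual to an HNN decomposition of $S$ with a
finitely generated base $B$ in its kernel. If the decomposition is ascending or
descending, then both groups fibre along $\phi$, by subsection \ref{fibred}.

Otherwise $S$ acts minimally on the Bass--Serre tree and preserves no line or
end. If $L_1$ and $L_2$ both contained hyperbolic elements, then all conjugates
of one such element would commute with the other, and their common axis would be
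$S$-invariant. So one of them, say $L_1$, consists of elliptic elements. It
cannot fix a unique end, so it fixes a vertex. Being normal, it lies in $B$.

Thus $p_1(B)$ is a finitely generated subgroup of the preimage of $\ker\phi$, and
it contains $L_1$. By Lemma \ref{fg}(b), it has finite index in that preimage.
\end{proof}

The next proof counts homology in a tower of $p$-covers, in the spirit of
\cite{CE}.

\begin{prop}\label{both}
If $\G_1$ and $\G_2$ both fibre along some $\phi:Q\to\Z$, then $h(Q)\le2$.
\end{prop}

\begin{proof}
Suppose that $h(Q)\ge3$. By Proposition \ref{poly}, $\ker\phi$ is virtually
nilpotent of Hirsch length at least 2. Its preimage in $\G_i$ is a non-abelian
surface group that contains $L_i$.

\smallskip\noindent{\em Passing to finite index.}
Choose a free subgroup $E_i\subset L_i$ of rank two. Surface groups of negative
Euler characteristic are residually free, so the surface group has a map to a
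free group that is injective on $E_i$. By M.~Hall's theorem, the image of $E_i$
is a free factor of a subgroup of finite index. Hence some subgroup of finite
index in the surface group contains $E_i$ and has a map to $\Z^2$ that sends
$E_i$ onto $\Z^2$. Inside this subgroup choose a characteristic subgroup $K_i^*$
of finite index in the surface group. Choose also a characteristic, torsion-free,
nilpotent subgroup $P^*$ of finite index in $\ker\phi$.

Let $H$ consist of the elements of $S$ whose images in $\G_1$, $\G_2$ and $Q$ lie
in $K_1^*$, $K_2^*$ and $P^*$. It is normal in $S$ and has finite index in the
kernel of $S\to\Z$. Put $K_i=p_i(H)$ and $L_i'=L_i\cap H$. The image of $L_i'$ in
$H_1(K_i,\Q)$ has rank at least 2. Fix a prime $p$ for which its image in
$H_1(K_i,\F_p)$ has dimension at least 2, for $i=1,2$.

The image of $H$ in $Q$ is torsion-free, nilpotent and not cyclic. So its
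abelianisation modulo torsion is $\Z^r$ with $r\ge2$. The resulting map
$H\to\Z^r$ factors through each $K_i$ and kills each $L_i'$. Choose $t\in S$, with
non-zero image in $\Z$, that acts trivially on both groups $H_1(K_i,\F_p)$. Then
$H\rtimes\<t\>$ has finite index in $S$, so it has a presentation with some
finite number $m$ of relators.

\smallskip\noindent{\em The homology of the fibres.}
Let $k$ be a power of $p$ and let $\Delta=(\Z/k)^r$. Write $H_k$ and $K_{i,k}$ for
the kernels of the maps from $H$ and $K_i$ onto $\Delta$. The ring
$\Lambda=\F_p\Delta$ is local, and its maximal ideal $J$ satisfies $J^{rk}=0$. Let
$M_i=\Lambda\otimes_{\Z K_i}I_i$, where $I_i$ is the augmentation ideal of $K_i$.
There is a natural inclusion $H_1(K_{i,k},\F_p)\subset M_i$, and
$M_i/JM_i=H_1(K_i,\F_p)$.

Apply Fox calculus to the standard presentation of $K_i$. It shows that $M_i$ is
the quotient of $\Lambda^d$ by a cyclic submodule, where
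$d=\dim H_1(K_i,\F_p)$. Take two elements of $L_i'$ that are independent in
$M_i/JM_i$. Their classes in $M_i$ lift to part of a basis of $\Lambda^d$, so they
generate a submodule of dimension at least $2k^r-k^r$. This submodule is spanned
by the classes of their conjugates. Hence the image of $L_i'$ in
$H_1(K_{i,k},\F_p)$ has dimension at least $k^r$.

The element $t$ acts trivially on $M_i/JM_i$ and on its quotient
$\Delta/p\Delta=J/J^2$. So it acts trivially on each $J^jM_i/J^{j+1}M_i$.
Therefore $(t-1)^{rk}=0$ on $M_i$, and $t^{p^rk}$ acts trivially on $M_i$.

\smallskip\noindent{\em The count.}
Let $S_k=H_k\rtimes\<t^{p^rk}\>$. By the previous paragraph,
$H_1(K_{i,k},\F_p)$ injects into $H_1(p_i(S_k),\F_p)$. Consider the maps
$$L_1'\times L_2'\to S_k\to p_1(S_k)\times p_2(S_k).$$
By the K\"unneth formula, the composite has rank at least $k^{2r}$ on
$H_2(-,\F_p)$. But $S_k$ has index $p^rk^{r+1}$ in $H\rtimes\<t\>$, so
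$$k^{2r}\le\dim H_2(S_k,\F_p)\le mp^rk^{r+1}.$$
As $r\ge2$, this fails for large $k$.
\end{proof}

\subsection{Proof of Theorem \ref{two}}\label{finish}

Now $n=2$. We are free to replace $Q$ by a subgroup of finite index and each
$\G_i$ by its preimage.

Suppose that $S$ is finitely presented. By Lemma \ref{one}, it suffices to prove
that $h(Q)\le2$. If this fails, then by Proposition \ref{poly} we may assume
either that $Q$ is torsion-free nilpotent and not cyclic, with $h(Q)\ge3$, or
that $Q=P\rtimes\Z$ with $P=\Z^2$ and hyperbolic monodromy.

\smallskip\noindent{\em The nilpotent case.}
Choose a rational plane in $H^1(Q,\R)$, and let $\Sigma_i$ be the set of its
points that pull back into $\Sigma(\G_i)$. By Lemma \ref{one},
$\Sigma_1\cup\Sigma_2$ contains every non-zero rational point. Its complement is
a finite union of rational polyhedral cones, so $\Sigma_1\cup\Sigma_2$ is the
whole punctured plane. The sets $\Sigma_i$ are open and neither is the whole
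punctured plane. By connectedness they meet, and they meet in a rational point.
This contradicts Proposition \ref{both}.

\smallskip\noindent{\em The case $Q=P\rtimes\Z$.}
Let $K_i$ be the preimage of $P$ in $\G_i$. By Proposition \ref{both}, we may
assume that $K_1$ is not finitely generated.

We claim that if $C$ is an edge group of a standard tree for either factor, then
$\bar C$ is a subgroup of finite index in $P$. By Lemmas \ref{edge} and
\ref{fg}(a), some $\<g\>\subset Q$ has finitely many orbits on $Q/\bar C$. If
$\bar C$ had infinite index in $P$, then $Q/\bar C\to Q/P=\Z$ would have infinite
fibres, and this would be impossible. If $\bar C$ is not contained in $P$, then
$\bar C\cap P=1$ and $Q/\bar C$ is a finite union of free $P$-orbits. A power of
$g$ acts on each of them as a translation or a hyperbolic affine map of $\Z^2$.
Such a map has infinitely many orbits, so the claim is proved.

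By the claim and Lemma \ref{edge}, if one factor has a standard tree then the
other fibres along $Q\to\Z$. So $\G_2$ has no standard tree and is Kleinian. By
Proposition \ref{klein}, $\G_1$ is not Kleinian. By the claim it is not a free
product. Thus $\G_1$ is toroidal, its edge groups inject into $P$, and $K_2$ is a
surface group.

The edge stabilisers for the action of $S$ on the JSJ tree of $\G_1$ are
isomorphic to subgroups of finite index in $K_2$. They are finitely presented, as
is $S$, so the vertex stabilisers are finitely presented \cite[\S4]{GL}. (This is
the homotopical form of \cite[Lemma 3.2]{BH}.) Choose a vertex group
$V\subset\G_1$ that is not virtually abelian, and let $V'$ be the preimage of
$\bar V$ in $\G_2$. Then $p_1^{-1}(V)$ is the fibre product of $V$ and $V'$ over
$\bar V$. It meets both factors non-trivially.

Suppose that $\bar V\not\subset P$. Then $\bar V$ has finite index in $Q$, so it
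has no non-trivial cyclic normal subgroup. A Seifert fibre subgroup of $V$ would
lie in an edge group and hence inject. So $V$ is Kleinian, and Proposition
\ref{klein} is contradicted.

Therefore $\bar V\subset P$, and $V'$ is a non-abelian surface group. By
\cite{Mil} and \cite[\S4]{BM}, if a finitely presented subgroup of $V\times V'$
meets such a factor $V'$ non-trivially, then its intersection with $V$ is
finitely generated. So $V$ has a finitely generated normal subgroup with quotient
$\bar V\cong\Z^2$. If $V$ is Kleinian, this contradicts Lemma \ref{fg}(b). If $V$
is Seifert, the image of this normal subgroup in the base orbifold group has
finite index, so the quotient is virtually cyclic. This final contradiction shows
that $h(Q)\le2$.

\smallskip\noindent{\em The converse.}
We may assume that $Q=Q_0$. A fibre product of two finitely presented groups over
an abelian group $Q$ is finitely presented provided that each non-zero
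$\phi\in H^1(Q,\R)$ satisfies $\phi\in\Sigma(\G_1)$ or $-\phi\in\Sigma(\G_2)$
\cite{MP}. By hypothesis and the symmetry of $\Sigma(\G_2)$, this holds for
rational $\phi$. It holds for all $\phi$ because the cones are rational.
\hfill$\square$

\begin{example}\label{ex1}
Let $\G$ be the group of the Whitehead link and let $f:\G\to\Z^2$ be its
abelianisation. The only classes that do not fibre lie on the two coordinate axes
\cite{Th}. Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. By
Theorem \ref{two}, the group $\{(g,g'):f(g)=Af(g')\}$ is finitely presented,
although neither of its intersections with the factors is finitely generated.
\end{example}

\section{More than two factors}

\subsection{Reduced factors}

We shall need an elementary fact about modules.

\begin{lemma}\label{module}
Let $A$ be a $\Z[\Z^2]$-module that is finitely generated over $\Z[\ker\phi]$ for
every epimorphism $\phi:\Z^2\to\Z$. Then $A$ is a finitely generated abelian
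group.
\end{lemma}

\begin{proof}
The hypothesis passes to subquotients. So we may assume that $A$ is an integral
domain generated by units $x^{\pm1},y^{\pm1}$, the images of a basis of $\Z^2$.
Its field of fractions is a finite extension of $F_0(x)$, where $F_0$ is the prime
field.

Suppose that $A$ is not finitely generated as a group. Then the field has a
discrete valuation $v$ that is non-negative on $\Z$ and non-zero on $\Z^2$.
Indeed, if $x$ is transcendental we extend the $x$-adic valuation. Otherwise we
have a number field in which one of $x^{\pm1},y^{\pm1}$ is not integral. Now $v$
is bounded below on each finitely generated module over
$\Z[\ker v|_{\Z^2}]$, but it is not bounded below on $A$.
\end{proof}

\begin{prop}\label{red}
Theorem \ref{many} holds when all the $\G_i$ are reduced.
\end{prop}

\begin{proof}
The hypotheses of section \ref{pairs} are satisfied. For
$I\subset\{1,\dots,n\}$, let $S_I$ be the image of $S$ in $\prod_{i\in I}\G_i$. We
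show by induction on $|I|$ that $G_i:=\G_i/(S_I\cap\G_i)$ is virtually polycyclic
for all $i\in I$. The case $|I|=2$ is Proposition \ref{poly}. So we may suppose
that $1,2,3\in I$ and $i=1$.

For distinct $i,j\in I$, let $B_{ij}$ be the image of $S_I\cap(\G_i\times\G_j)$ in
$G_i$. By the inductive hypothesis for $I\smallsetminus\{j\}$, the group
$G_i/B_{ij}$ is virtually polycyclic. There is an $S$-equivariant isomorphism
$B_{ij}\cong B_{ji}$, since both groups equal
$$\bigl(S_I\cap(\G_i\times\G_j)\bigr)\big/
\bigl((S_I\cap\G_i)\times(S_I\cap\G_j)\bigr).$$
So $\ker p_2$ acts trivially on $B_{12}$. As in \cite{BM}, it follows that
$B_{13}$, which lies in the image of $\ker p_2$, centralises $B_{12}$. Thus
$A=B_{12}\cap B_{13}$ is abelian and $G_1/A$ is virtually polycyclic. We must show
that $A$ is finitely generated.

By symmetry, each of $G_1,G_2,G_3$ is abelian-by-(virtually polycyclic). Each
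contains an $S$-equivariant copy of $A$ as a normal subgroup. P.~Hall \cite{Ha}
proved that finitely generated groups of this kind satisfy the maximal condition
on normal subgroups. We deduce:

\smallskip\noindent
$(*)$ {\em Let $H$ be normal, with cyclic quotient, in a subgroup of finite index
in $S$. If $p_i(H)$ is finitely generated for some $i\le3$, then $A$ is a
finitely generated $\Z H$-module.}

\smallskip\noindent
Indeed, let $H_i$ be the image of $H$ in $G_i$. Then $A\cap H_i$ is a finitely
generated $\Z H$-module by Hall's theorem, and $A/(A\cap H_i)$ is virtually
cyclic.

The kernels of $p_1,p_2,p_3$ all act trivially on $A$. So the image of $S$ in
${\rm Aut}(A)$ is a quotient of each of $Q_{12},Q_{13},Q_{23}$, and it is
virtually polycyclic. Choose $S'\subset S$ of finite index whose image $Y$ in
${\rm Aut}(A)$ is poly-$\Z$. If $Y$ is trivial, apply $(*)$ with $H=S'$.

Otherwise, take an epimorphism $Y\to\Z$ and apply Lemma \ref{one} to $S'$ and the
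three pairs of indices. At least two of $p_1(S'),p_2(S'),p_3(S')$ fibre along this
epimorphism. Hence $h(Y)\le2$, by Proposition \ref{both}. Shrinking $S'$, we may
assume that $Y$ is $\Z$ or $\Z^2$. By Lemma \ref{one} and $(*)$, the module $A$ is
finitely generated over the kernel of every epimorphism $Y\to\Z$. This completes
the proof if $Y=\Z$, and Lemma \ref{module} completes it if $Y=\Z^2$.
\end{proof}

\subsection{Polycyclic and Seifert factors}

\begin{proof}[Proof of Theorem \ref{many}]
Passing to subgroups of finite index, we may assume that each $\G_i$ satisfies
(\ref{rad}), with polycyclic normal subgroup $R_i$. The image $S^*$ of $S$ in
$\prod\G_i/R_i$ is finitely presented, because the kernel is polycyclic. By
hypothesis $S^*$ meets each non-trivial factor, so Proposition \ref{red} applies
to it.

Let $X_i=S\cap(\G_i\times\prod_{j\ne i}R_j)$. The image of $X_i$ in $\G_i/R_i$ is
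the intersection of $S^*$ with that factor. Hence $\G_i/p_i(X_i)R_i$ is virtually
polycyclic, and so is $\G_i/p_i(X_i)$. Finally, $p_i(X_i)/L_i$ is a quotient of
$X_i/L_i$, which embeds in the polycyclic group $\prod_{j\ne i}R_j$.
\end{proof}

\begin{example}\label{ex2}
Let $\G=K\rtimes\<t\>$ be the group of the figure-eight knot, with $K$ free of
rank two. Let $S_0$ be the kernel of the map $K^3\to\Z^2$ that adds the three
abelianisations. It surjects onto each pair of factors, so it is finitely
presented \cite{BHMS2}. Then $S=S_0\rtimes\<(t,t,t)\>$ is a finitely presented
subdirect product in $\G^3$. Each $\G/L_i=\G/[K,K]$ is a lattice in Sol.
\end{example}

\subsection{Decision problems}

\begin{proof}[Proof of Corollary \ref{decide}]
(1) It is enough to treat a subgroup of finite index in $S$. The membership
problem for $p_i(S)$ in the $i$-th factor is solvable \cite{FW}. So we may assume
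that $S$ is subdirect and that each $\G_i$ satisfies (\ref{rad}). Put
$R=\prod R_i$. Choose a minimal set $I$ of indices for which the kernel of
$$S\to D^*=\prod_{i\in I}\G_i/R_i$$
is $S\cap R$. The image of $S$ is finitely presented and, by minimality, it meets
every factor of $D^*$. By Proposition \ref{red}, it contains a normal subgroup of
$D^*$ with virtually polycyclic quotient. The membership problem is solvable in
virtually polycyclic groups.

Given $g\in D$, we can therefore decide whether its image in $D^*$ lies in the
image of $S$. If so, we search for $s\in S$ with the same image. Then $g\in S$ if
and only if $s^{-1}g\in S\cap R$. We decide this using the word problem in $D/R$
and the membership problem in $R$.

(2) Finitely generated subgroups of Kleinian groups are separable
\cite{Ag2,Wi}, so we may assume that $S$ is subdirect. Choose a minimal $I$ such
that $S$ injects into $D_I=\prod_{i\in I}\G_i$, and let $S_I$ be its image.
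Theorem \ref{many} applies to $S_I$ and to its subgroups of finite index. In a
virtually polycyclic group, the product of any two subgroups is closed in the
profinite topology \cite{LW}. So $S_IC$ is closed in $D_I$ for every subgroup $C$,
and the subgroups of finite index in $S_I$ are closed too.

It follows that $D_I$ induces the full profinite topology on $S_I$. Now $S$ is the
graph of a homomorphism from $S_I$ to the product of the other factors. This
homomorphism is continuous and its target is residually finite, so $S$ is closed
in $D$.

All subgroups of finite index in a Kleinian group are conjugacy separable
\cite{HWZ}, and this property passes to finite direct products \cite{MM}. The rest
of the argument is standard. Suppose that $u,v\in S_I$ are not conjugate in $S_I$.
If they are not conjugate in $D_I$, a finite quotient of $D_I$ shows this.
Otherwise $v=gug^{-1}$ with $g\notin S_IC$, where $C$ is the centraliser of $u$ in
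$D_I$. Choose a normal subgroup $D'\subset D_I$ of finite index with
$g\notin D'S_IC$. Then $u$ and $v$ are not conjugate in the conjugacy separable
group $D'S_I$.
\end{proof}

\section{A conjecture for three or more factors}

Theorem \ref{many} gives a necessary condition for finite presentability, and we
have not proved a converse. There is a natural candidate for one.

Let $S$ be as in section \ref{pairs}. Each $\G_i/L_i$ is finitely presented, so
$L_i$ is the normal closure in $S$ of a finite set. The kernel of
$S\to\G_1\times\G_2$ is virtually polycyclic modulo $L_3\times\dots\times L_n$, so
it too is the normal closure of a finite set. Hence the image of $S$ in each pair
of factors is finitely presented, and is described by Theorem \ref{two}.

\begin{conjecture}
A subdirect product of reduced 3-manifold groups that meets every factor is
finitely presented if its image in each pair of factors is finitely presented.
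\end{conjecture}

For free and surface factors this is a theorem of \cite{BHMS2}. The new difficulty
is that the images in pairs may have infinite index, as in Example \ref{ex1}.

One may also ask whether Theorem \ref{many} holds for free-by-cyclic groups.
Theorem \ref{cosets} is valid for all groups, but the witnesses that we
constructed depend on the boundary of $\Hy^3$ having dimension two. We do not know
what should replace them.

\end{document}
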